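# Efficient identifying formulae and variable elimination with hidden variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a causal graph without hidden variables, the g-formula identifies an interventional mean and its plug-in estimator attains the variance bound of the model. We determine when a formula with both properties exists in the presence of hidden variables. The result covers every graph and every identifiable mean under a joint intervention. Efficiency is measured against all equality constraints of the model, including Verma constraints. A polynomial-time algorithm replaces certain bidirected edges by directed ones. If no bidirected edge remains in the relevant part of the graph, the algorithm yields an efficient formula. Otherwise, no expression made of finitely many sums and arbitrary pointwise operations gives the efficient influence function on all finite state spaces, and so no identifying formula is efficient. This happens for the napkin graph and for the front-door graph with an instrument. The same reduction tells exactly which variables are informative among those that do not cause the outcome under the intervention.

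## 1 Introduction

A causal graph usually offers many formulae for the same effect. They agree under the model, but their plug-in estimators have different variances. For a point treatment and a graph without hidden variables, Guo, Perković and Rotnitzky (2023), building on Rotnitzky and Smucler (2020), showed how to choose among them. The g-formula is efficient, and a graphical reduction removes every variable that is not needed to attain the variance bound.

With hidden variables, identification is completely understood (Tian and Pearl, 2002; Shpitser and Pearl, 2006), but efficiency is not. The observed law satisfies conditional independences and Verma constraints, which the formulae produced by identification algorithms generally fail to exploit. Explicit efficient estimators are available for special classes of graphs. Outside these classes, it has not been known whether an efficient formula remains to be found or does not exist.

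Theorem 1 settles this question for every identifiable interventional mean. Algorithm 1 either produces an efficient formula, whose plug-in estimator is the maximum likelihood estimator, or certifies that there is none. The negative answer applies to a class much larger than the formulae of the do-calculus, and it applies to the efficient influence function itself. In that case the analyst needs a numerical projection or an iterative fit.

Theorem 2 concerns the design of a study. Without hidden variables, instruments and non-ancestors of the outcome are never informative. With hidden variables they can be, and the reduced graph shows exactly which ones are.

## 2 Motivation

A bidirected edge stands for a hidden common cause. Consider first the graph
$$A\to Y\leftarrow Z,\qquad A\leftrightarrow W\leftrightarrow Y. \tag{1}$$
The mean of $Y$ when $A$ is set to $a$ equals $\mathbb E(Y\mid A=a)$. The variable $W$ causes neither $A$ nor $Y$, and adjusting for it introduces bias. Nevertheless, an efficient estimator must use it. The only constraint is that $Z$ is independent of $(A,W)$, so the model is that of the directed graph obtained by orienting $A\to W\to Y$. Writing the target in terms of the factors of that graph gives the efficient formula
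$$\sum_{z,w}\mathbb E(Y\mid a,z,w)\,p(w\mid a)\,p(z). \tag{2}$$

Now consider
$$Z\to A\to M\to Y,\qquad A\leftrightarrow Y. \tag{3}$$
Without $Z$, the front-door formula is efficient. With $Z$, the likelihood has the factor $p(a\mid z)\,p(y\mid z,a,m)$, and two of its margins are constrained. Its sum over $y$ is free of $m$, and its sum over $a$ is free of $z$.

Correcting an influence function for one constraint disturbs the other. We will show that these corrections travel along arbitrarily long chains of states, whereas a formula with $d$ nested sums cannot follow a chain of length greater than $2^d$. In general, either the relevant edges can be oriented as in (1), or two constraints interlock as in (3).

## 3 Technical background

### 3.1 Relation to earlier work

Bhattacharya, Nabi and Shpitser (2022) obtained explicit efficient influence functions for a class of point treatments in mb-shielded graphs, whose nested models are Bayesian networks. Phung and Shpitser (2026) described the orthocomplement of the tangent space of conditional independence models, and noted that the projection is unknown even for the Bell graph. Nabi, Guo and Liu (2026) characterized the efficient influence function as a projection under a single Verma constraint. Wei (2026) computed it for any graph with finite state spaces, by solving linear systems whose size grows with the state spaces. We determine when such a numerical step can be avoided.

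The closest result in spirit is due to Drton and Richardson (2008). They showed that a Gaussian covariance graph model has a rational maximum likelihood estimator exactly when all its edges can be oriented. Our orientation rule is an analogue, for nested models, of the edge replacements of Tian (2005) and Zhang and Spirtes (2005) for ancestral graphs. The use of parameterizing sets and of perturbations by interaction terms follows Evans (2018).

The locality argument in Appendix C.4 adapts the moving twist of Cai, Fürer and Immerman (1992). That languages with summation are local is due to Hella et al. (2001); see Brijder et al. (2019) for an application to matrix inversion.

### 3.2 Mixed graphs and the nested Markov model

Let $\mathcal G$ be an acyclic directed mixed graph on $V$. For $U\subseteq V$, let $\mathrm{Pa}(U)$ be the set of vertices with a directed edge to a vertex of $U$. Let $\mathrm{Sib}(U)$ be the set of vertices with a bidirected edge to a vertex of $U$. The *family* and the *heads* of $U$ are
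$$\mathrm{Fa}(U)=U\cup\mathrm{Pa}(U),\qquad \mathrm{Hd}(U)=U\setminus\mathrm{Pa}(U).$$
A nonempty set is *connected* if the bidirected edges within it connect it. The *districts* of $U$ are its maximal connected subsets. We write $U\setminus v$ for $U\setminus\{v\}$.

Each variable $X_v$ has a finite state space $\mathfrak X_v$, and all laws are strictly positive. Define classes of kernels $\mathcal N(U)$ recursively, starting from $\mathcal N(\emptyset)=\{1\}$.

- If $U$ has districts $C_1,\dots,C_k$ with $k\ge2$, then $\mathcal N(U)$ consists of the products $\prod_i q_{C_i}$ with $q_{C_i}\in\mathcal N(C_i)$.
- If $C$ is connected, then $\mathcal N(C)$ consists of the positive functions $q$ of $x_{\mathrm{Fa}(C)}$ such that $\sum_{x_h}q\in\mathcal N(C\setminus h)$ for every head $h$.

The *nested Markov model* is $\mathcal N(\mathcal G)=\mathcal N(V)$.

To *delete* a head $h$ of a district $C$ of $U$ is to pass to $U\setminus h$, replacing the factor $q_C$ by $\sum_{x_h}q_C$. Call a set *identified* if it can be obtained from $V$ by deletions. Then
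$$U\text{ is identified}\iff U\text{ contains every connected set whose heads lie in }U. \tag{4}$$
Indeed, the first vertex deleted from a connected set is one of its heads. For the converse, delete vertices outside $U$ for as long as possible.

We use the following facts from Tian and Pearl (2002), Evans and Richardson (2019, Theorem 5.4 and Corollary 5.6), Evans (2018) and Richardson et al. (2023).

**(N1)** For $P\in\mathcal N(\mathcal G)$, the kernel $q_U$ of an identified set does not depend on the order of deletions. For any topological order, the factor of a district $C$ of $U$ is $\prod_{v\in C}q_U(x_v\mid x_{<v})$.

**(N2)** For each connected identified set $K$, take the conditional probabilities of $X_{\mathrm{Hd}(K)}$ given $X_{\mathrm{Pa}(K)}$ under $q_K$, omitting one level of each head. These are smooth coordinates on $\mathcal N(\mathcal G)$. They range over an open set, and $p$ is a polynomial in them. If $U$ is identified, those with $K\subseteq U$ are coordinates on $\mathcal N(U)$.

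**(N3)** Suppose $\mathcal G$ is the latent projection of a causal graph with unrestricted hidden variables. Then the positive observed laws form a subset of $\mathcal N(\mathcal G)$ of full dimension, and $q_U=p\{x_U\mid \mathrm{do}(x_{V\setminus U})\}$.

Induction on the definition also gives a *subgraph property*. If $\mathcal G$ is obtained from $\mathcal G'$ by removing edges, then $\mathcal N(\mathcal G)\subseteq\mathcal N(\mathcal G')$. Every set identified in $\mathcal G'$ is then identified in $\mathcal G$, with the same kernel.

### 3.3 The interventional mean

Let $A$ and $Y$ be disjoint sets of treatments and outcomes. Let $D$ consist of $Y$ and the vertices with a directed path to $Y$ that avoids $A$. Treatments without a child in $D$ have no effect, so we assume $A=\mathrm{Pa}(D)\setminus D$.

The effect is identifiable exactly when all districts $D_i$ of $D$ are identified sets (Shpitser and Pearl, 2006; Richardson et al., 2023). We assume this throughout. The mean of $f(X_Y)$ when $X_A$ is set to $a$ is then
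$$\Psi(P)=\sum_{x_D}f(x_Y)\prod_i q_{D_i}\Big|_{x_A=a},\qquad P\in\mathcal N(\mathcal G). \tag{5}$$
The sets $D$ and $D_i$ always refer to the original graph.

### 3.4 Efficient formulae and uninformative variables

A *score* is the derivative of $\log p$ along a smooth curve in the model. The efficient influence function $\varphi$ is the unique score such that $\mathbb E(\varphi s)$ is the derivative of $\Psi$ along any curve with score $s$. It depends smoothly on $P$.

For an identified set $U$, let $\varphi_U$ be the derivative of $\log q_U$ along a curve with score $\varphi$. By (N1), $\varphi$ is the orthogonal sum, over the districts $R$ of $V$, of
$$\varphi_R=\sum_{v\in R}\{\mathbb E(\varphi\mid x_{\le v})-\mathbb E(\varphi\mid x_{<v})\}. \tag{6}$$

To ask whether an efficient formula exists, we must say what a formula is.

**Definition 1 (Expression).** Allow any number of indices ranging over each $\mathfrak X_v$. The basic expressions are $p(x)$, $f(x_Y)$ and $1\{x_v=x_v'\}$. Further expressions are formed by finitely many uses of two operations:

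1. applying a fixed real function to finitely many expressions;
2. summing an expression over one index.

The *depth* is the largest number of nested sums. A *closed form* is a single expression that is valid for all finite state spaces, all $f$ and all $a$, where $a$ is a tuple of free indices.

Expressions include conditional expectations, the output of the do-calculus, augmented weighting formulae and inverse-variance weights. They do not include limits.

**Definition 2 (Efficient identifying formula).** An *identifying formula* is a closed form $\chi(P)$ that is defined for all positive laws and equals $\Psi(P)$ on $\mathcal N(\mathcal G)$. Its pointwise operations must be differentiable where they are used. Following Guo, Perković and Rotnitzky (2023), it is *efficient* if its nonparametric influence function equals $\varphi$ at every $P\in\mathcal N(\mathcal G)$.

For formulae that use only arithmetic operations, these requirements are rational identities. By (N2) and (N3), it is then equivalent to impose them only on the interior of the hidden variable model.

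**Definition 3 (Uninformative variable).** A vertex $j$ is *uninformative* if not observing $X_j$ leaves the variance bound unchanged, for all finite state spaces, $f$, $a$ and $P\in\mathcal N(\mathcal G)$. Otherwise it is *informative*.

The bound based on $X_U$ is $\sup_s\{\mathbb E(\varphi s)\}^2/\mathbb E\{\mathbb E(s\mid X_U)^2\}$. By the Cauchy–Schwarz inequality, it equals $\mathbb E\varphi^2$ if $\varphi$ is a function of $x_U$. Otherwise it is larger, as $s=\varphi$ shows. Thus $j$ is uninformative exactly when $\varphi$ is always free of $x_j$, and all uninformative variables can be discarded together.

## 4 Graph reduction

The proofs for this section are in Appendix A.

### 4.1 Maximal arid graphs

A graph is *maximal arid* if it satisfies two conditions.

**(M1)** A connected set with one head is a singleton.

**(M2)** If a connected set has exactly two heads, they are siblings.

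By (M1), no vertex is both a parent and a sibling of another.

The *maximal arid projection* of $\mathcal G$ has an edge $u\to w$ whenever $u$ is a parent of a connected set whose only head is $w$. It has an edge $u\leftrightarrow w$ whenever no such directed edge joins $u$ and $w$, and some connected set has exactly the heads $u,w$. The projection is maximal arid and has the same nested model as $\mathcal G$ (Shpitser, Evans and Richardson, 2018).

### 4.2 Orienting bidirected edges

**Definition 4 (Covered edge).** Let $u\leftrightarrow w$, and let $L$ be the district of $\mathrm{Pa}(w)\cup\{u\}$ that contains $u$. The edge is *covered at $w$* if
$$\mathrm{Pa}(L)\subseteq\mathrm{Pa}(w),\qquad \mathrm{Sib}(L)\subseteq L\cup\mathrm{Sib}(w)\cup\{w\}.$$

**Lemma 1.** *In a maximal arid graph, replacing an edge $u\leftrightarrow w$ covered at $w$ by $u\to w$ gives a maximal arid graph with the same model. An identified set that does not contain $w$ remains identified, with the same kernel.*

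**Definition 5 (Domination).** A head $w$ of a connected set $K$ *dominates* $K$ if
$$\mathrm{Fa}(K)\setminus w\subseteq\mathrm{Pa}(w)\cup\{K\cap\mathrm{Sib}(w)\},\qquad \mathrm{Sib}(K)\subseteq K\cup\mathrm{Sib}(w).$$

When $K$ is a district of $V$, this says simply that every other vertex of $\mathrm{Fa}(K)$ is a parent or a sibling of $w$.

**Lemma 2.** *In a maximal arid graph, if $w$ dominates a set with at least two vertices, then some edge is covered at $w$.*

### 4.3 The reduction algorithm

**Algorithm 1.**

1. Replace $\mathcal G$ by its maximal arid projection.
2. While some edge $u\leftrightarrow w$ is covered at a vertex $w\notin D$, replace it by $u\to w$. Call the result $\mathcal G^\circ$. Let $F$ be the union of the districts of $\mathcal G^\circ$ that meet $D$.
3. While some district within $F$ has at least two vertices and is dominated by a head $w$, replace every edge $u\leftrightarrow w$ by $u\to w$. Call the result $\mathcal G^*$.

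All statements below hold for any order of choices in the loops. Step 3 does not change $\mathrm{Fa}(F)$, which we compute in $\mathcal G^\circ$.

**Proposition 1.** *Algorithm 1 runs in polynomial time. The graphs $\mathcal G^\circ$ and $\mathcal G^*$ are maximal arid and have the model $\mathcal N(\mathcal G)$. In $\mathcal G^\circ$, each $D_i$ is identified with its original kernel, and $\mathrm{Pa}(D)\setminus D=A$.*

## 5 Characterizing efficient formulae and informative variables

By Proposition 1, $\Psi$ depends only on the factors of the districts within $F$. Hence $\varphi=\sum_{R\subseteq F}\varphi_R$. The next result, proved in Appendix B, says that Step 2 has removed everything it should.

**Proposition 2.** *Let $R\subseteq F$ be a district of $\mathcal G^\circ$ and let $h$ be a head of $R$. Then $\varphi_R$ depends on $x_h$ for some state spaces, $f$, $a$ and $P$.*

Our main result is proved in Appendix C.

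**Theorem 1 (Existence of an efficient formula).** *For an identifiable interventional mean, the following are equivalent.*

1. *There is an efficient identifying formula.*
2. *The efficient influence function has a closed form.*
3. *No vertex of $F$ has a bidirected edge in $\mathcal G^*$.*

*When they hold, an efficient identifying formula is $\chi(P)=\Psi(P^*)$, where*
$$p^*(x)=\prod_{v\in F}p(x_v\mid x_{\mathrm{Pa}^*(v)})\prod_{v\notin F}|\mathfrak X_v|^{-1} \tag{7}$$
*and $\mathrm{Pa}^*$ denotes parents in $\mathcal G^*$. If $\varphi^0$ is the influence function of any identifying formula, then*
$$\varphi=\sum_{v\in F}\big\{\mathbb E(\varphi^0\mid x_v,x_{\mathrm{Pa}^*(v)})-\mathbb E(\varphi^0\mid x_{\mathrm{Pa}^*(v)})\big\}. \tag{8}$$

Thus, whenever an efficient formula exists, one is obtained by evaluating any identifying formula at (7). The likelihood factorizes over the districts of $\mathcal G^*$, so at a positive empirical law this gives the maximum likelihood estimator.

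The second result is proved in Appendix D. It holds whether or not an efficient formula exists.

**Theorem 2 (Variable elimination).** *A vertex outside $D$ is informative if and only if it belongs to $\mathrm{Fa}(F)$. Every vertex of $Y$ is informative. In particular, if $Y=D$, the set of informative variables is $\mathrm{Fa}(F)$.*

## 6 Examples

**Example 1.** In graph (1), $D=\{Z,Y\}$. Step 2 orients $A\to W$ and stops, so $F=\{Z,W,Y\}$. The head $Y$ dominates $\{W,Y\}$, and Step 3 orients $W\to Y$. Theorem 1 gives (2), and Theorem 2 shows that $W$ is informative. If $Z$ is removed, Step 2 goes on to orient $Y\to W$, and $W$ becomes uninformative.

**Example 2 (Front door).** In graph (3), no edge is oriented. The district $\{A,Y\}$ has family $\{Z,A,M,Y\}$. It is not dominated by $Y$ because of $Z$, nor by $A$ because of $M$. No formula for the effect on $Y$ is efficient, and the instrument $Z$ is informative.

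For the effect of $A$ on $M$ in the same graph, $F=\{M\}$ and $\mathbb E(M\mid a)$ is efficient. The answer therefore depends on the target as well as on the model.

**Example 3 (Napkin).** Take $W\to Z\to A\to Y$ with $A\leftrightarrow W\leftrightarrow Y$. No edge is oriented, and $F=\{W,A,Y\}$. No formula is efficient, and all four variables are informative. The first conclusion holds even if $A$ is required to be binary; see Remark C.1.

**Example 4 (Bell graph).** For $A\to Y\leftrightarrow W\leftarrow Z$, the target is $\mathbb E(Y\mid a)$. No edge is oriented, so its efficient influence function has no closed form. It follows that the projection onto the tangent space, left open by Phung and Shpitser (2026), has none either.

## 7 Concluding remarks

The negative part of Theorem 1 concerns one expression for all finite state spaces, including those of the treatments. For fixed state spaces, $\varphi$ is a rational function given by Cramer's rule. Bounding only some of the state spaces may allow further closed forms, and we have not classified these.

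Theorem 2 does not classify the vertices of $D\setminus Y$. Some of them may be uninformative through the cancellations that Guo, Perković and Rotnitzky (2023) characterized for graphs without hidden variables. We have not obtained the corresponding criterion for mixed graphs.

---

Appendix A proves that the reduction is sound. Appendix B develops perturbations of the model and uses them to prove Proposition 2. Appendices C and D prove the two theorems.

## Appendix A. Graph reduction

### A.1 Parameterizing sets

A connected set $K$ is a *witness* for $S$ if $\mathrm{Hd}(K)\subseteq S\subseteq\mathrm{Fa}(K)$. Let $\mathcal S(U)$ be the collection of sets that have a witness contained in $U$. In a maximal arid graph, (M1) and (M2) give
$$\text{if $w$ is a head of a witness $K$ for $\{t,w\}$, then } t\in\mathrm{Pa}(w)\text{ or }t\in K\cap\mathrm{Sib}(w). \tag{9}$$
In particular, a pair with a witness is adjacent.

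**Lemma A.1.** *If removing edges from a graph does not change $\mathcal S(V)$, it does not change the model.*

*Proof.* Each $S\in\mathcal S(V)$ has exactly one identified witness. To find one, delete vertices outside a given witness for as long as possible, and take the district containing it. For uniqueness, two witnesses share the last vertex of $S$ in a topological order. Their union is connected and its heads lie in both, so (4) applies.

By (N2), the dimension of the model is therefore $\sum_{S\in\mathcal S(V)}\prod_{v\in S}(|\mathfrak X_v|-1)$. The smaller model is thus an open subset of the larger. It is defined among positive laws by polynomial equations. The larger model has a polynomial parameterization, so these equations hold on all of it. ∎

### A.2 Proof of Lemma 1

Write $\mathcal G$ for the given graph. Let $\mathcal G''$ be $\mathcal G$ with $u\to w$ added, and let $\mathcal G'$ be $\mathcal G''$ without $u\leftrightarrow w$. These are acyclic because $\mathrm{Pa}(u)\subseteq\mathrm{Pa}(w)$.

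Let $K$ be connected in $\mathcal G''$. If $w\notin K$, it is connected in all three graphs, with the same heads and family.

If $w\in K$, then $K\setminus L$ is connected in both $\mathcal G$ and $\mathcal G'$. This is because a vertex outside $L$ with a sibling in $L$ is $w$ or a sibling of $w$. Moreover, $\mathrm{Pa}(L)\cup(L\setminus u)\subseteq\mathrm{Pa}(w)$. Hence, in both graphs, the heads of $K\setminus L$ are heads of $K$ in $\mathcal G''$. Its family contains that of $K$, except that $u$ may be missing in $\mathcal G$. When $u$ belongs to the set to be witnessed, we can adjoin it in $\mathcal G$ through $u\leftrightarrow w$.

The three graphs therefore have the same $\mathcal S(V)$, and so the same model.

To check (M1) in $\mathcal G'$, it suffices to consider a connected set $K\ni w$ with one head. Then $K\setminus L=\{w\}$ by (M1) in $\mathcal G$. Since $w$ has no sibling in $L$ in $\mathcal G'$, we get $K=\{w\}$. For (M2), the two heads form a pair in $\mathcal S(V)$, so they are adjacent in $\mathcal G$ and in $\mathcal G'$. The edge is bidirected because both are heads.

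Finally, let $U\not\ni w$ be identified in $\mathcal G$, and let $K$ be connected in $\mathcal G''$ with heads in $U$. If $w\in K$, then (4) applied to $K\setminus L$ gives $w\in U$, which is false. Hence $w\notin K$ and $K\subseteq U$. So $U$ is identified in $\mathcal G''$, and the subgraph property completes the proof. ∎

### A.3 Proof of Lemma 2

Let $w$ dominate $K$, and put $N=K\cap\mathrm{Sib}(w)\neq\emptyset$. For $u\in N$, let $L_u$ be the set in Definition 4. No parent of $w$ is a sibling of $w$, so domination gives
$$L_u\subseteq K,\qquad \mathrm{Sib}(L_u)\subseteq L_u\cup\mathrm{Sib}(w)\cup\{w\},\qquad \mathrm{Pa}(L_u)\subseteq\mathrm{Pa}(w)\cup N.$$
Suppose every $L_u$ has a parent $t(u)\in N$. Let $N_0$ be a cycle of the map $t$. Then $\{w\}\cup\bigcup_{u\in N_0}L_u$ is connected and has $w$ as its only head, contrary to (M1). Hence some $L_u$ has all its parents in $\mathrm{Pa}(w)$. ∎

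### A.4 Proof of Proposition 1

Consider the union of $\mathcal G$ and its projection. It is acyclic, because each new directed edge goes from an ancestor to a descendant. Let $K$ be connected in the union. For each new edge within $K$, adjoin the connected set that defines the edge. The enlarged set is connected in $\mathcal G$, and its heads are heads of $K$. By (4), each $D_i$ is identified in the union. It is thus identified in the projection, with the same kernel.

A connected set whose only head is in $D_i$ lies in $D_i$, so $D$ acquires no new parents. By Lemma 1, Step 2 preserves all these properties.

In Step 3, orienting an edge into $w$ leaves $w$ a dominating head of its district. By Lemma 2, each iteration of Step 3 is therefore a sequence of the moves in Lemma 1.

Each move removes a bidirected edge. The sets needed for the projection are found by deleting vertices outside a given singleton or pair for as long as possible. The running time is therefore polynomial. ∎

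## Appendix B. Perturbations and completeness of the reduction

### B.1 Enlarging the state spaces

We allow $a$ to be drawn from a known distribution $\pi$. The target and $\varphi$ are linear in $\pi$. We say that a property holds *always* if it holds for all state spaces, $f$, $\pi$ and $P$.

An *extension* gives some vertices additional coordinates. By induction, the product of a member of $\mathcal N(U)$ on the old coordinates and one on the new coordinates lies in $\mathcal N(U)$. Deletions act on the two factors separately. We extend $P$, its kernels and $\pi$ by uniform factors and keep the same symbols. The function $f$ ignores new coordinates.

**Lemma B.1.** *An extension does not change $\varphi$ or any $\varphi_U$.*

*Proof.* Permuting the values of a new coordinate preserves the model, the target and $P$. It therefore preserves the efficient influence function. That function is thus tangent to the submanifold of laws fixed by all such permutations. These laws are the extensions of the old ones, and $\Psi$ is unchanged on them. ∎

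When signs $\xi_v\in\{\pm1\}$ are attached to the vertices of $S$, put $\xi_S=\prod_{v\in S}\xi_v$. Let $[s]_S$ and $[s]_\emptyset$ be the uniform averages of $\xi_Ss$ and $s$ over these signs.

For $q\in\mathcal N(U)$ and a head $v$ of $U$, write
$$E_vg=\sum_{x_v}qg\Big/\sum_{x_v}q.$$
A score $s$ of $q$ induces the score $E_vs$ on $U\setminus v$.

A *gap* of a connected set $C$ is a nonempty subset of $\mathrm{Fa}(C)$ that is not in $\mathcal S(C)$. Every gap omits a head of $C$, since otherwise $C$ would be a witness.

**Lemma B.2.** *Let $h$ be a head of a connected set $C$. Let $\emptyset\ne S\subseteq\mathrm{Fa}(C)\setminus h$, and suppose no gap of $C$ contains $S\cup\{h\}$. Let $q\in\mathcal N(C)$, and let $g$ be a function of $x_{\mathrm{Fa}(C)}$ with $|g|<1$ and $E_hg=0$. After attaching new signs to $S$,*
$$q\,(1+\xi_Sg)\in\mathcal N(C).$$
*Deletions leading to a set $U$ turn this kernel into $q_U(1+\xi_Sg_U)$, where $g_U$ is free of the new signs and vanishes if $h\notin U$.*

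We call this a perturbation of *type* $(h,S)$.

*Proof.* Use induction on $|C|$, and let $v$ be a head. If $v=h$ or $v\in S$, summing over $v$ removes the perturbation.

Otherwise, every set between $S\cup\{h\}$ and $\mathrm{Fa}(C)\setminus v$ has a witness in $C$. Since $h$ and $v$ have no children in $C$, the witness contains $h$ and omits $v$. It therefore lies in the district $C'$ of $C\setminus v$ that contains $h$. Hence $\mathrm{Fa}(C')=\mathrm{Fa}(C)\setminus v$, and no gap of $C'$ contains $S\cup\{h\}$.

The sum over $v$ is $q_{C\setminus v}(1+\xi_SE_vg)$. The other districts of $C\setminus v$ have factors free of $x_h$, so $\sum_{x_h}q_{C'}E_vg=0$. Apply the induction hypothesis to $C'$. ∎

**Lemma B.3.** *Let $\emptyset\neq S\notin\mathcal S(U)$ and $q\in\mathcal N(U)$, and attach new signs to $S$. There is an operator $\mathcal E$ such that $\mathcal E[s]_S=0$ for every score $s$ of $\mathcal N(U)$ at the extension of $q$. The operator is a composition of averages over vertices outside $S$. Their weights are positive and depend continuously on $q$.*

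*Proof.* Use induction on $|U|$; the empty case is trivial. If $U$ has a head $v\notin S$, then $[E_vs]_S=E_v[s]_S$, and we apply the hypothesis to $U\setminus v$.

Suppose all heads are in $S$. If $U$ is connected, then $S\not\subseteq\mathrm{Fa}(U)$, so $[s]_S=0$. Otherwise, take a head $v$ of $U$ and its district $C$. The scores of the other districts are free of $\xi_v$, so they do not contribute to $[s]_S$. Apply the hypothesis to $C$. ∎

For the rest of this appendix the graph is $\mathcal G^\circ$.

**Lemma B.4.** *Let $C$ be connected and identified, and let $S$ be a gap of $C$. Suppose $\varphi_C$ is always a sum of terms, each free of some $x_v$ with $v\in S$. Then there is a head $h\notin S$ such that $\varphi_C$ is always free of $x_h$.*

*Proof.* Enlarge $S$ to a maximal gap and choose a head $h\notin S$. Fix $P$ and put $g=\varphi_C-E_h\varphi_C$. By Lemma B.2, $q_C(1+\varepsilon\xi_Sg)\in\mathcal N(C)$ for small $\varepsilon$. By (N2), it is the kernel of a law $P^\varepsilon$ that tends to the extension of $P$.

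Let $s$ be $\varphi_C$ at $P^\varepsilon$. The assumption gives $[s]_S=0$. The kernel of $C\setminus h$ is unperturbed, and the score induced on it has $\xi_S$-coefficient $\varepsilon E_h(g[s]_\emptyset)$. Lemma B.3 gives $\mathcal EE_h(g[s]_\emptyset)=0$. Let $\varepsilon\to0$ and use Lemma B.1:
$$0=\mathcal EE_h(g\varphi_C)=\mathcal EE_h(g^2).$$
The weights are positive, so $g=0$. ∎

### B.2 Proof of Proposition 2

Call the deletion of a head $h$ from a district $C$ *silent* if $\varphi_C$ is always free of $x_h$. A silent deletion leaves the score unchanged. Starting from $V$, make silent deletions for as long as possible, ending at $T$. Then $\varphi=\varphi_T$.

It suffices to show that $T$ contains $D$ and is a union of districts of $V$. Each district within $F$ is then a district of $T$, so none of its heads can be deleted silently.

*Step 1: $D\subseteq T$.* Let $v=v_0\to\dots\to v_l$ be a path in $D$ ending in $Y$. Take all state spaces to be $\{\pm1\}$, and set
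$$f=x_{v_l},\qquad p(x)\propto\prod_{r=1}^l(1+x_{v_{r-1}}x_{v_r}/2). \tag{10}$$
At the law $p(x)(1+\theta x_v)$, the subgraph property gives $\Psi=2^{-l}\theta$. Hence $\mathbb E(\varphi X_v)\ne0$.

Suppose $v\notin T$. Vary $q_T$ with score $\varphi_T$, keeping the conditional laws in (10) for the vertices outside $T$. This curve has score $\varphi$. It lies in the model of the subgraph in which vertices outside $T$ have no siblings and $v$ has no parents. The law of $X_v$ is therefore constant along it. This gives $\mathbb E(\varphi X_v)=0$, a contradiction.

*Step 2: all deletions outside $T$ are silent.* Suppose $U$ reduces to $T$ by silent deletions, and $h\notin T$ is a head of a district $C$ of $U$. Then $\varphi_C=\varphi_{C\cap T}$ and $h\notin\mathrm{Fa}(C\cap T)$. So deleting $h$ is silent.

We also show, by induction on $|U|$, that $U\setminus h$ reduces silently to $T$. Let $h_1$ be the first vertex in the given reduction, and suppose $h_1\ne h$. By induction, $U\setminus\{h_1,h\}$ reduces silently to $T$. It remains to check that deleting $h_1$ from $U\setminus h$ is silent. This is clear if $h_1\notin C$. Otherwise $\varphi_{C\setminus h}=\varphi_C$ is free of $x_{h_1}$, and only one district of $C\setminus h$ has $h_1$ in its family. The score of that district is thus free of $x_{h_1}$.

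*Step 3: a restriction on gaps.* Let $K\not\subseteq T$ be connected. Delete vertices outside $T\cup K$ for as long as possible, and let $C$ be the district containing $K$. By construction and (4),
$$\emptyset\neq\mathrm{Hd}(C)\setminus T\subseteq\mathrm{Hd}(K).$$
We claim that no gap of $C$ contains $\mathrm{Hd}(C)\setminus T$.

By Step 2, $\varphi_C=\sum_B\varphi_B$, where $B$ runs over the districts of $T$ within $C$. This is free of the heads outside $T$. If such a gap existed, Lemma B.4 would make $\varphi_C$ always free of a head $h\in T$. Only the term with $h\in B$ can involve $x_h$. So $h$ could be deleted silently from $T$, which is impossible.

*Step 4: no bidirected edge leaves $T$.* Suppose one does. For $w\notin T$, let $K_w$ be the union of all connected sets that contain $w$ and have their heads in $T\cup\{w\}$. It is itself such a set. Choose $w$ to maximize $|K_w|$ and write $K=K_w$. Then $|K|\ge2$.

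Apply Step 3 to $K$. Maximality gives $C=K$, so $w$ is a head of $K$ and lies in no gap of $K$. By (9), every vertex of $\mathrm{Fa}(K)\setminus w$ is a parent of $w$ or a sibling of $w$ in $K$.

Now let $z\in\mathrm{Sib}(K)\setminus K$. By maximality of $K$, the vertex $z$ is outside $T$ and has no child in $K$. There is no edge $w\to z$, since otherwise $K_z\supseteq K\cup\{z\}$. Step 3 applied to $K\cup\{z\}$ shows that $\{w,z\}$ has a witness. The two vertices are adjacent, so $w\leftrightarrow z$.

Thus $w$ dominates $K$, and some edge is covered at $w$ by Lemma 2. But $w\notin D$ by Step 1. This contradicts the construction of $\mathcal G^\circ$. ∎

## Appendix C. Proof of Theorem 1

### C.1 The positive implications

Assume condition 3. For every positive $P$, the law $P^*$ lies in $\mathcal N(\mathcal G^*)=\mathcal N(\mathcal G)$. Kernels are computed by sums and ratios, so $\Psi(P^*)$ is an expression.

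Take a topological order of $\mathcal G^*$, which is also one of $\mathcal G^\circ$. For $P$ in the model, (N1) shows that the factor of each district $R\subseteq F$ of $\mathcal G^\circ$ is $\prod_{v\in R}p(x_v\mid x_{\mathrm{Pa}^*(v)})$. Hence $\Psi(P^*)=\Psi(P)$.

The formula depends on $P$ only through these conditional laws. Its influence function is therefore a sum over $v\in F$ of functions of $(x_v,x_{\mathrm{Pa}^*(v)})$ with conditional mean zero given $x_{\mathrm{Pa}^*(v)}$. Each such function is a score, because $\{v\}$ is a district of $\mathcal G^*$. So the formula is efficient. This is the argument of Guo, Perković and Rotnitzky (2023) for the g-formula. Projecting $\varphi^0$ onto these orthogonal spaces gives (8).

Condition 1 implies condition 2 by the chain rule, because $\partial p(x')/\partial p(x)$ is a product of equality indicators.

It remains to rule out a closed form for $\varphi$ when condition 3 fails. Fix a district $R\subseteq F$ of $\mathcal G^*$ with $|R|\ge2$. No head dominates it. Its parents and its internal edges are the same in $\mathcal G^\circ$ and $\mathcal G^*$.

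### C.2 Two interlocking gaps

**Lemma C.1.** *There is a head $m$ of $R$ with the following property. For each head $h_0$ of $R$, there are state spaces, $f$, $\pi$ and $P$ such that:*

*(a) $\varphi_R$ at $P$ depends on $x_{h_0}$;*

*(b) at any law obtained from $P$ by an extension and a change of $q_R$, the target is unchanged by every perturbation of $q_R$ of type $(h,S)$ with $m\in S\cup\{h\}$.*

*Proof.* Suppose first that $R$ is a district of $\mathcal G^\circ$. Then (a) is Proposition 2. By Lemma B.2, a perturbation changes at most one factor in (5), and multiplies it by $1+\xi_Sg_{D_i}$. Averaging over the new signs removes this change. So (b) holds for any $m$.

Now suppose $R$ arose in Step 3. There are sets $C_0\supset\dots\supset C_k=R$, where $C_0$ is a district of $\mathcal G^\circ$. Each $C_r$ is a district of $C_{r-1}\setminus w_r$, and the head $w_r$ dominated $C_{r-1}$ when it was processed. Let $w=w_i$ be the first of these vertices with a sibling in $R$ in $\mathcal G^\circ$. It exists because $w_k$ has one. Put $C=C_{i-1}$.

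*We first show that $w\in D$.* Work in $\mathcal G^\circ$. Let $K$ be the largest connected set containing $w$ with heads in $R\cup\{w\}$. By (4), $R\cup\{w\}\subseteq K\subseteq C$. Every vertex of $\mathrm{Fa}(K)\setminus w$ is a parent or a sibling of $w$, and the siblings belong to $K$ by maximality.

Let $z\in\mathrm{Sib}(K)\setminus K$. It has no child in $K$, so if $z\in C$ it is a sibling of $w$. Otherwise $z=w_r$ for some $r<i$. Then $z$ has no sibling in $R$, so $R\subseteq\mathrm{Pa}(z)$. An edge $w\to z$ would leave $z$ as the only head of $K\cup\{z\}$, contrary to (M1). Hence $w\leftrightarrow z$.

Thus $w$ dominates $K$. By Lemma 2 and the construction of $\mathcal G^\circ$, we have $w\in D$.

*We next evaluate the target on a family of laws.* Take a path $w=v_0\to\dots\to v_l$ in $D$ ending in $Y$. In $\mathcal G^*$, all of $\mathrm{Fa}(C)\setminus w$ are parents of $w$. So the path meets $\mathrm{Fa}(C)$ only in $w$. Give its vertices the states $\pm1$, let $f=x_{v_l}$, and put
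$$p(x)\propto q_R\,(1+x_wb)\prod_{r=1}^l(1+x_{v_{r-1}}x_{v_r}/2). \tag{11}$$
Here $q_R\in\mathcal N(R)$ is arbitrary, and $b$ is a function of $x_{\mathrm{Fa}(R)}$ with $|b|<1$. This law belongs to $\mathcal N(\mathcal G^*)$. We claim that, for a head $m$ of $R$ depending only on the graph,
$$\Psi(P)=\sum\nu\,E_mb. \tag{12}$$
In (12), $E_m$ is taken under $q_R$. The weights $\nu\ge0$ on $x_{\mathrm{Fa}(R)\setminus m}$ have total mass $2^{-l}$ and are determined by $\pi$ and $q_{R\setminus m}$.

In a topological order of $\mathcal G^*$, each $w_r$ is last in $C_{r-1}$. By (N1), the kernel of $C$ in $\mathcal G^\circ$ is thus proportional to $q_R(1+x_wb)$. By the subgraph property, we may compute (5) with all bidirected edges not within $C$ removed. Summing over the path replaces $f$ by $2^{-l}x_w$.

Let $D_1$ be the set $D_i$ that contains $w$, and follow a sequence of deletions from $C$ to $C\cap D_1$. Deleting a vertex from the district of $w$ averages the conditional mean of $X_w$ over that vertex. Other deletions leave this mean unchanged. There are two cases.

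- If no vertex of $R$ is deleted, then $R\subseteq D_1$. Equation (12) holds for any head $m$, because $\sum_{x_m}q_Rb=q_{R\setminus m}E_mb$.
- Otherwise, let $m$ be the first vertex of $R$ to be deleted. Until then $R\cup\{w\}$ lies in one district. So no vertex of $\mathrm{Fa}(R)$ has been averaged over, $m$ is a head of $R$, and its deletion replaces $b$ by $E_mb$. Apart from $\pi$, the index $x_m$ now occurs only in a factor $q_{D_i}$ with $m\in D_i$, if there is one, and can be summed out. All remaining weights come from $\pi$ and kernels of subsets of $C\setminus\{w,m\}$. These kernels are determined by $q_{R\setminus m}$, since $q_{C\setminus w}$ is proportional to $q_R$.

This proves (12).

*Finally, we verify (a) and (b).* A perturbation with $m\in S\cup\{h\}$ leaves $q_{R\setminus m}$ unchanged, so $\nu$ is uniform in the new signs. If $m\in S$, then $E_mb$ is unchanged as well. If $m=h$, it changes by $\xi_SE_m(gb)$, which contributes zero to (12). This gives (b).

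For (a), use states $\pm1$ and put $s=\prod_{v\in\mathrm{Fa}(R)}x_v$. Take $b=s/2$ and $q_R\propto1+\theta s$. This kernel is in $\mathcal N(R)$ because its sum over any head is uniform. By (12), $\Psi=2^{-l-1}\theta$. At $\theta=0$, the law of $X_{\mathrm{Fa}(R)}$ is uniform and $\mathbb E(\varphi_Rs)\ne0$. So $\varphi_R$ depends on every vertex of $\mathrm{Fa}(R)$. ∎

**Lemma C.2.** *For any head $m$ of $R$, there are heads $h,h'$ and maximal gaps $S,S'$ such that*
$$h\in S'\setminus S,\qquad h'\in S\setminus S',\qquad m\in S'\cap(S\cup\{h\}).$$

*Proof.* No head dominates $R$, so by (9) every head lies in a gap. Among the maximal gaps containing $m$, choose $S'$ with the most heads. Choose a head $h'\notin S'$ and a maximal gap $S\ni h'$. By the choice of $S'$, some head $h$ lies in $S'\setminus S$. If $m\notin S$, take $h=m$. ∎

### C.3 Propagation along a chain

Take $m$ from Lemma C.1 and $h,h',S,S'$ from Lemma C.2. Take $P$ from Lemma C.1 with $h_0=h$. Call the coordinates of this law *original*.

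Set $(h_{k-1},S_k)=(h,S)$ for odd $k$, and $(h_{k-1},S_k)=(h',S')$ for even $k$. Then $h_k\in S_k$ and $h_{k-1}\notin S_k$.

Fix $n$. Give each of $h$ and $h'$ a new coordinate in $\{1,\dots,n\}$, called its *position*. For $k\le n$ and $v\in S_k$, attach a sign $\xi_{k,v}$ to $v$. Define
$$\eta_k=\prod_{v\in S_k}\xi_{k,v},\qquad u_0=1,\qquad u_k=1\{h_k\text{ has position }k\}\,\eta_k.$$
For small $\varepsilon\in\mathbb R^n$, let $P^\varepsilon$ be the extension of $P$ with $q_R$ replaced by
$$q^\varepsilon=q_R\Big(1+\sum_{k=1}^n\varepsilon_ku_{k-1}u_k\kappa_k\Big). \tag{13}$$
Here $\kappa_1=\varphi_R-E_h\varphi_R\neq0$. The other $\kappa_k$ are functions of the original coordinates of $\mathrm{Fa}(R)$, chosen below.

We have $\sum_{x_{h_{k-1}}}q_Ru_{k-1}\kappa_k=0$. For $k=1$ this holds by centring, and for $k>1$ by summing over $\xi_{k-1,h_{k-1}}$. Adding the $k$th term to the preceding ones is thus a perturbation of type $(h_{k-1},S_k)$. Hence $P^\varepsilon$ lies in the model.

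The family has two kinds of symmetry.

- Flipping a sign $\xi_{k,v}$ on all states reverses $\varepsilon_k$ and $\varepsilon_{k+1}$.
- The map $\sigma_k$ that flips $\xi_{k,h_k}$ only on the states of $h_k$ with position $k$ has the same effect.

Both preserve $f$ and $\pi$, so they commute with the formation of $\varphi_R$.

Set $\varepsilon_r=0$ for $r>k$. Let $\psi_k$ be the coefficient of $\eta_k$ in $\varphi_R$ at $P^\varepsilon$, evaluated where $h_k$ has position $k$.

**Lemma C.3.** *The functions $\kappa_k$ can be chosen so that each $\psi_k$ is odd in each of $\varepsilon_1,\dots,\varepsilon_k$, and*
$$\psi_k=\varepsilon_1\cdots\varepsilon_k\{\psi_k^*+o(1)\},$$
*where $\psi_k^*$ is a nonzero function of the original coordinates.*

*Proof.* We proceed by induction, choosing $\kappa_k=\psi_{k-1}^*$ for $k\ge2$. Let $q'$ and $P'$ be the kernel and law with $\varepsilon_k$ also set to zero.

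*Step 1: $\psi_k$ is free of the new coordinates of $h_{k-1}$.* The marginal law of $X_{\mathrm{Fa}(R)}$ is $\omega q^\varepsilon$. The function $\omega>0$ comes from the other districts and depends only on original coordinates.

By Lemma C.1(b), $\Psi$ is constant on the kernels $q'(1+\eta_kg)$, where $g$ is free of the signs $\xi_{k,v}$ and $\sum_{x_{h_{k-1}}}q'g=0$. Differentiating within this affine family at $q^\varepsilon$ gives
$$\sum\omega\,q'\,g\,[\varphi_R]_{S_k}=0$$
for all such $g$. Hence $\omega[\varphi_R]_{S_k}$ is constant in the state of $h_{k-1}$.

*Step 2: symmetry.* Flipping the signs $\xi_{k,v}$ shows that $\varphi_R$ depends on them only through $\eta_k$, and that $\psi_k$ is odd in $\varepsilon_k$.

For $r<k$, the map $\sigma_r$ changes no argument on which $\psi_k$ depends. If $h_r=h_k$, this is because the position is $k\neq r$. If $h_r=h_{k-1}$, it follows from Step 1. So $\psi_k$ is unchanged when $\varepsilon_r$ and $\varepsilon_{r+1}$ are both reversed. It is therefore odd in each of $\varepsilon_1,\dots,\varepsilon_k$, and smoothness gives the stated expansion.

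Flipping any $\xi_{r,v}$ with $r\neq k$ preserves the product $\varepsilon_1\cdots\varepsilon_k$. So $\psi_k^*$ is free of all signs. Together with Step 1, this shows that it is a function of the original coordinates.

*Step 3: $\psi_k^*\neq0$.* The kernel of $R\setminus h_{k-1}$ does not depend on $\varepsilon_k$. Apply Lemma B.3, with the set $S_k$, to the score that $\varphi_R$ induces on this kernel. The operator does not average over $h_k\in S_k$, so we may fix the position of $h_k$ at $k$. Differentiating in $\varepsilon_k$ at zero gives
$$\mathcal E\,E_{h_{k-1}}\Big\{\frac{\partial\psi_k}{\partial\varepsilon_k}+\frac{q_R}{q'}\,u_{k-1}\kappa_k\,\varphi_R(P')\Big\}=0,$$
with all averages computed from $q'$.

For $k=1$, this reads $\mathcal EE_h(\psi_1^*+\kappa_1^2)=0$.

For $k\ge2$, averaging over $\xi_{k-1,h_{k-1}}$ turns $u_{k-1}\varphi_R(P')$ into $1\{h_{k-1}\text{ has position }k-1\}\,\psi_{k-1}$. Divide by $\varepsilon_1\cdots\varepsilon_{k-1}$ and let these parameters tend to zero. The result is
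$$\mathcal E\,E_{h_{k-1}}(\psi_k^*+\kappa_k^2/n)=0.$$
In both cases the weights are positive and $\kappa_k\neq0$. Hence $\psi_k^*\ne0$. ∎

### C.4 Expressions are local

Allow $\pi(x_A)$ as a further basic expression. Let $\varepsilon^{(k)}$ be $\varepsilon$ with its $k$th entry reversed.

**Lemma C.4.** *Consider an expression of depth at most $d$ and an interval $I\subseteq\{1,\dots,n\}$ with $|I|\ge2^d$. Suppose no free index has a state with position in $I$. Then, for every $k\in I$, the expression has the same value at $P^\varepsilon$ and $P^{\varepsilon^{(k)}}$.*

*Proof.* Use induction on the expression. By (13), $p^\varepsilon(x)$ involves $\varepsilon_k$ only if $h_k$ has position $k$. This settles the basic expressions. Pointwise operations, and sums over vertices other than $h$ and $h'$, preserve the conclusion.

For a sum over the states of $h$ or $h'$, consider the terms with a given position $r$. Split $I$ into two intervals of length at least $2^{d-1}$. Choose one that omits $r$, and choose $k'$ in it.

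Compose the maps $\sigma_i$ for $\min(k,k')\le i<\max(k,k')$. The composition carries $P^{\varepsilon^{(k)}}$ to $P^{\varepsilon^{(k')}}$. It fixes the states of the free indices and preserves positions, $f$ and $\pi$. Expressions are invariant under such a relabelling, so the partial sum is the same at these two laws.

By the induction hypothesis for the shorter interval, each term at $P^{\varepsilon^{(k')}}$ equals its value at $P^\varepsilon$. Summing over $r$ completes the proof. ∎

*Completion of the proof of Theorem 1.* Suppose $\varphi$ has a closed form. Average it over $a$ with weights $\pi$ and apply (6) in $\mathcal G^*$. This gives an expression for $\varphi_R$ whose depth $d$ does not depend on $n$.

Take $n=2^d+1$ and give both $h$ and $h'$ position $n$. By Lemma C.4 with $I=\{1,\dots,n-1\}$, reversing $\varepsilon_1$ leaves $\varphi_R$ unchanged at all such states. It therefore leaves $\psi_n$ unchanged. But $\psi_n$ is odd in $\varepsilon_1$ and is not identically zero, by Lemma C.3. This is a contradiction. ∎

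**Remark C.1.** Maximality of the gaps is used only to meet the hypothesis of Lemma B.2. For the napkin graph, we may instead take $(h,S)=(Y,\{Z,W\})$ and $(h',S')=(W,\{Z,Y\})$. The uniform law on states $\pm1$, with $f=x_Y$, satisfies Lemma C.1(a) for $h_0=Y$. No coordinate is added to $A$, so it remains binary.

## Appendix D. Proof of Theorem 2

We work in $\mathcal G^\circ$. Since $\varphi=\sum_{R\subseteq F}\varphi_R$, every vertex outside $\mathrm{Fa}(F)$ is uninformative.

For $j\in Y$, take the uniform law on states $\pm1$, with $f=x_j$ and the score $s=x_j$. For $j\in A$, take a child $v\in D$, the law (10) and the score $s=x_jx_v$. In both cases $\mathbb E(\varphi s)\neq0$, while $\mathbb E(s\mid x_{V\setminus j})=0$. So $j$ is informative.

Now let $j\in\mathrm{Fa}(F)\setminus(D\cup A)$, and suppose that $\varphi$ is always free of $x_j$. Choose a topological order in which $j$ and its descendants come last. Among the districts within $F$ whose family contains $j$, let $R$ be the one whose last vertex $v$ is latest. Then $v$ is a head of $R$, and it is $j$ or a descendant of $j$. No other district within $F$ has both $j$ and $v$ in its family.

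If $v=j$, then $\varphi_R$ is always free of $x_v$, contrary to Proposition 2. So $v\ne j$, and $\varphi_R$ is always the sum of a term free of $x_j$ and a term free of $x_v$. By Lemma B.4 and Proposition 2,
$$\text{no gap of $R$ contains }\{j,v\}. \tag{14}$$
In particular, (9) gives $j\to v$ or $j\leftrightarrow v$.

### D.1 The case $j\to v$

Here $v\notin D$, since $\mathrm{Pa}(D)\subseteq D\cup A$. As $R$ meets $D$, we have $|R|\ge2$.

For each $t\in\mathrm{Fa}(R)\setminus\{j,v\}$, (14) gives a witness for $\{j,v,t\}$. This witness has $v$ as a head, so $j$ is not a head of it. It is therefore a witness for $\{v,t\}$. By (9), $v$ dominates $R$. Lemma 2 gives an edge covered at $v\notin D$, a contradiction.

### D.2 The case $j\leftrightarrow v$

Take a directed path from $j$ to $v$. Its second vertex is not a sibling of $j$. Let $t\ne j$ be the last vertex on the path that is not a sibling of $j$. The vertices after $t$ lie in $R$, so $t\in\mathrm{Fa}(R)\setminus v$.

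By Proposition 2, we can choose state spaces, $f$, $a$ and $P$ such that
$$g=\varphi_R-E_v\varphi_R=\mathbb E(\varphi\mid x_{\le v})-\mathbb E(\varphi\mid x_{<v})\neq0.$$
Put $S=\{j,t\}$ and attach signs to these two vertices.

*Suppose $j$ and $t$ are not adjacent.* By (14) and Lemma B.2, $p(1+\varepsilon\xi_Sg)$ lies in the model for small $\varepsilon$. Let $\varphi^\varepsilon$ be its efficient influence function, which is free of $\xi_j$.

The margin over the set $U$ of predecessors of $v$ is unperturbed. The score that $\varphi^\varepsilon$ induces on it has $\xi_S$-coefficient $\varepsilon\,\mathbb E(g[\varphi^\varepsilon]_\emptyset\mid x_U)$. By (9), $S\notin\mathcal S(U)$. Apply Lemma B.3, divide by $\varepsilon$ and let $\varepsilon\to0$. This gives $\mathcal E\,\mathbb E(g^2\mid x_U)=0$, a contradiction.

*Suppose instead that $j\to t$.* The law $p(1+\rho\xi_S)$ is a product of two laws in the model, so it lies in the model. We claim that, for small $\varepsilon$, the law
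$$p\,(1+\rho\xi_S)(1+\varepsilon\xi_Sg)$$
also lies in the model, and that its kernels $q_{D_i}$ do not depend on $\varepsilon$.

Repeat the induction of Lemma B.2 on the district containing $j$ and $v$.

- While $j$ and $v$ remain, no vertex of the path from $t$ up to but excluding $v$ can be deleted from this district. The first one to be deleted would still have its successor, a sibling of $j$, in the district.
- Deleting $v$ removes the last factor, because $E_vg=0$.
- Deleting $j$ also removes it. The child $t$ of $j$ must then lie outside the district, so the factor $1+\rho\xi_S$ is not part of the sum over $\xi_j$.
- Deleting any other head replaces $g$ by its average. By (14), the new district of $v$ satisfies the same hypotheses, exactly as in Lemma B.2.

This proves membership in the model. Since $j\notin D$, the last factor has disappeared by the time any $D_i$ is reached, which proves the claim.

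Let $\varphi^\rho$ be the efficient influence function at $p(1+\rho\xi_S)$. The target does not depend on $\varepsilon$, and $\varphi^\rho$ is free of $\xi_j$. With expectations under the extension of $P$, we obtain
$$0=\mathbb E\{\varphi^\rho(1+\rho\xi_S)\xi_Sg\}=\rho\,\mathbb E(\varphi^\rho g).$$
Dividing by $\rho$ and letting $\rho\to0$ gives $0=\mathbb E(\varphi g)=\mathbb E(g^2)$, again a contradiction. Hence $j$ is informative. ∎
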